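\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newtheorem*{conjecture-a}{Conjecture A}
\newtheorem*{conjecture-b}{Conjecture B}
\newcommand{\Sg}{\mathfrak{S}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\nn}{\mathbf{n}}

\begin{document}

\title[Prime pairs and jumping champions]{Prime pairs and jumping champions under the Elliott--Halberstam conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 11N05; Secondary 11P32, 11N36.}
\keywords{Elliott--Halberstam conjecture; Hardy--Littlewood prime pair conjecture; Goldbach numbers; jumping champion; parity problem; Dirichlet polynomials.}

\begin{abstract}
The known results on jumping champions, the most common gaps between consecutive primes, assume the Hardy--Littlewood prime pair conjecture. We replace it by hypotheses on arithmetic progressions. For every $\varepsilon>0$ there are $\theta<1$ and $A$ such that, if the primes have level of distribution $\theta$, then the Hardy--Littlewood formula holds to within a factor $1\pm\varepsilon$ for almost all even differences up to $(\log x)^{A}$. Under the same hypothesis, almost all even integers in every interval $(x,x+(\log x)^{A}]$ are sums of two primes. If the Elliott--Halberstam conjecture holds for primes and for products of two primes, then the jumping champions tend to infinity. The main ingredient is an unconditional theorem on products of large primes in intervals of polylogarithmic length.
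\end{abstract}

\maketitle

\section{Introduction and statement of results}

In 1980, Erd\H{o}s and Straus \cite{ES} deduced from the Hardy--Littlewood prime pair conjecture that the most common gap between consecutive primes up to $x$ tends to infinity. Write
\[
N(x,d)=\sum_{\substack{p_n\le x\\ p_n-p_{n-1}=d}}1,
\qquad
\pi_2(x,d)=\sum_{\substack{p\le x\\ p-d\text{ prime}}}1 .
\]
A value of $d$ that maximizes $N(x,d)$ is a jumping champion for $x$. The prime pair conjecture predicts that $\pi_2(x,d)\sim\Sg(d)x/(\log x)^2$ for even $d$, where
\[
\Sg(d)=2\prod_{p>2}\Bigl(1-\frac1{(p-1)^2}\Bigr)\prod_{\substack{p\mid d\\ p>2}}\frac{p-1}{p-2}.
\]
We put $\Sg(d)=0$ for odd $d$.

Odlyzko, Rubinstein and Wolf \cite{ORW} conjectured that the champions greater than 1 are 4 and the primorials. Goldston and Ledoan \cite{GL1} showed that, on the prime pair conjecture, each fixed prime divides all large champions. They then proved \cite{GL2} that all large champions are primorials, assuming Hardy--Littlewood formulas for pairs and triples with differences up to $(\log x)^2$.

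These hypotheses are stronger than the twin prime conjecture. We ask how much can be recovered from the Elliott--Halberstam conjecture, which concerns one prime at a time. The obstacle is the parity problem. By Bombieri's asymptotic sieve \cite{Bom}, that conjecture determines $\pi_2(x,d)$ only up to an unknown factor between 0 and 2.

Matom\"aki, Radziwi\l\l\ and Tao \cite{MRT} proved unconditionally that the prime pair formula holds for almost all $d\le H$ when $H\ge x^{8/33+\varepsilon}$. They remarked that the Elliott--Halberstam conjecture should permit much smaller $H$, although their approach could never pass below $\log x$. Our first theorem reaches a power of $\log x$, and it needs only a fixed level of distribution less than 1. The hypotheses are stated precisely in the next section. Let $r(n)$ denote the number of ordered pairs of primes with sum $n$.

\begin{theorem}\label{t1}
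For every $0<\varepsilon<1$ there are $\theta<1$ and $A\ll\log(2/\varepsilon)$ with the following property. Suppose that the primes have level of distribution $\theta$, and let $\DD$ be an interval of at least $(\log x)^A$ integers.
\begin{enumerate}
\item[(i)] If $\DD\subset[1,x/\log x]$, then all but $o(|\DD|)$ of the even $d\in\DD$ satisfy
\[
\Bigl|\pi_2(x,d)-\Sg(d)\frac{x}{(\log x)^2}\Bigr|\le\varepsilon\,\Sg(d)\frac{x}{(\log x)^2}.
\]
\item[(ii)] If $\DD\subset(x,x+x/\log x]$, then the same holds with $r(d)$ in place of $\pi_2(x,d)$.
\end{enumerate}
\end{theorem}

\begin{corollary}
There are absolute constants $\theta_0<1$ and $A_0$ such that, if the primes have level of distribution $\theta_0$, then almost all even integers in every interval $(x,x+(\log x)^{A_0}]$ are sums of two primes. On the Elliott--Halberstam conjecture, the Hardy--Littlewood asymptotic formula holds for almost all even $d\le H$ whenever $\log H/\log\log x\to\infty$ and $H\le x/\log x$.
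\end{corollary}

The first assertion is the case $\varepsilon=1/2$ of the theorem, and the second follows on letting $\varepsilon$ tend slowly to zero. For almost all Goldbach numbers, intervals of polylogarithmic length were reached by Kaczorowski, Perelli and Pintz \cite{KPP} under the generalized Riemann hypothesis. Unconditionally, the length $x^{11/180}$ is obtained in Harman \cite[Chapter 10]{Har}.

Jumping champions depend on differences smaller than $\log x$. In this range we obtain a lower bound of the conjectured order.

\begin{theorem}\label{t2}
Assume Conjectures A and B. There is an absolute constant $\lambda_0>0$ such that, for every fixed even $W\ge2$, every fixed $0<\lambda\le\lambda_0$ and all sufficiently large $x$,
\[
\sum_{\substack{d\le\lambda\log x\\ W\mid d}}N(x,d)\asymp\frac{\lambda}{\phi(W)}\,\pi(x),
\]
with absolute implied constants. Furthermore, $\Sg(d^*)\to\infty$ as $x\to\infty$, uniformly over the jumping champions $d^*$ for $x$. In particular, the jumping champions tend to infinity, and so does the number of their distinct prime factors.
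\end{theorem}

For $W=2$ this is the order predicted by the Poisson law. Goldston, Pintz and Y\i ld\i r\i m \cite{GPY} proved the upper bound unconditionally, and a lower bound $\gg\lambda^5\pi(x)$ from a level of distribution above $0.971$. Their exponent is one less than the size of the tuple that is sieved, so the exponent 1 lies behind the parity barrier for that method. Lau \cite{Lau} has recently shown that, on the Elliott--Halberstam conjecture, every interval contains a positive proportion of the normalized gaps.

The main step toward Theorem \ref{t1} is unconditional and has the following consequence.

\begin{theorem}\label{t3}
There is an absolute constant $k_0$ such that the following holds for each fixed $k\ge k_0$, with $c=10^{-11}$. In any interval $\DD\subset(x,2x]$ of at least $(\log x)^{2k+12}$ integers, all but $o(|\DD|)$ of the even integers have the form
\[
p+p_1p_2\cdots p_{k+1},
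\]
where $p$ and the $p_i$ are primes and every $p_i$ exceeds $x^{c/k}$.
\end{theorem}

The size of the $p_i$ is the essential point. The method of Matom\"aki and Radziwi\l\l\ \cite{MR} breaks the parity barrier in intervals of length $H$ by using prime factors smaller than $H$. Small prime factors are likewise used in the work on almost primes of Evans \cite{Ev} and of Matom\"aki and Ter\"av\"ainen \cite{MT}, and in the recent work on shifted primes \cite{OAI}. Bombieri's sieve, at a fixed level, connects the primes only to integers whose prime factors exceed a fixed power of $x$.

We do without small factors as follows. Let $P_v(t)$ be the normalized Dirichlet polynomial over the primes near $e^v$. A product of such polynomials still obeys a mean value bound when one factor is slightly shortened. Hence $P_v(t)$ can contribute only if $e^{v/2}|P_v(t)|$ is much larger than its predecessors. For a given $t$, this cannot happen for more than a fixed proportion, less than 1, of the scales $v$. With $k$ factors, that proportion is raised to the $k$th power.

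The other ideas have known sources. Lemma \ref{switch} is a uniform version of a case of Bombieri's sieve, proved with smooth weights as in Tao \cite{Tao}. The treatment of exceptional values of $t$ follows \cite{MR}. The removal of a sieve majorant by Cauchy's inequality is in the manner of Green and Tao \cite{GT} and Conlon, Fox and Zhao \cite{CFZ}. The positivity argument in Theorem \ref{t2} is that of Bombieri and Davenport \cite{BD}. It has long been understood that their method gains from distribution hypotheses on the approximating function as well as on the primes; compare Goldston \cite{Gol}.

Theorems \ref{t1} and \ref{t2} remain conditional. We do not prove that the champions are primorials, and we have not computed $\theta_0$ or $A_0$.

\section{The Elliott--Halberstam conjectures}

Throughout, $L=\log x$, and $f_0(n)$ equals $\log n$ if $n$ is prime and 0 for all other integers. The primes have \emph{level of distribution} $\theta$ if, for every fixed $A$,
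\[
\sum_{q\le x^\theta}\max_{y\le x}\max_{(b,q)=1}\Bigl|\sum_{\substack{n\le y\\ n\equiv b\ (q)}}f_0(n)-\frac{y}{\phi(q)}\Bigr|\ll_A\frac{x}{L^A}.
\]
The Bombieri--Vinogradov theorem gives every $\theta<1/2$. The Elliott--Halberstam conjecture is the following.

\begin{conjecture-a}
The primes have level of distribution $\theta$ for every $\theta<1$.
\end{conjecture-a}

For Theorem \ref{t2} we also need its analogue for products of two primes. This is a special case of the generalized Elliott--Halberstam conjecture \cite{BFI}, \cite{Poly}.

\begin{conjecture-b}
Fix $a>0$, $\theta<1$ and $A$. Uniformly for $x^a\le X_1<X_2\le x^{1/3}$, the function $f(n)=\sum_{p\mid n,\ X_1<p\le X_2}f_0(n/p)$ satisfies
\[
\sum_{q\le x^\theta}\max_{y\le x}\max_{(b,q)=1}\Bigl|\sum_{\substack{n\le y\\ n\equiv b\ (q)}}f(n)-\frac1{\phi(q)}\sum_{\substack{n\le y\\ (n,q)=1}}f(n)\Bigr|\ll\frac{x}{L^A}.
\]
\end{conjecture-b}

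We shall use two standard estimates. The first is the upper bound sieve \cite{HR}. If $E=a_1a_2(a_1b_2-a_2b_1)\ne0$, then the number of $n$ in an interval of length $Y\ge2$ for which $a_1n+b_1$ and $a_2n+b_2$ are both prime is
\begin{equation}\label{sieve}
\ll\frac{Y}{(\log Y)^2}\prod_{p\mid a_1a_2}\Bigl(1-\frac1p\Bigr)^{-1}\prod_{p\mid E}\Bigl(1-\frac1p\Bigr)^{-1}.
\end{equation}
Here it is useful to recall that $\Sg(d)\asymp d/\phi(d)$ for even $d>0$, and that
\begin{equation}\label{phisum}
\sum_{d\le Y,\ q\mid d}\frac{d}{\phi(d)}\ll\frac{Y}{\phi(q)}.
\end{equation}
The second estimate is \cite[Lemma 2.1]{GY}. For $K\ge1$ with $\log K\ll\log Y$, we have
\begin{equation}\label{gy}
\sum_{\substack{m\le Y\\ (m,K)=1}}\frac{\mu(m)}{\phi(m)}\log\frac Ym=\Sg(K)+O\bigl(e^{-c\sqrt{\log Y}}\bigr)
\end{equation}
for some $c>0$.

In what follows, $x$ is sufficiently large in terms of all fixed parameters, and $o(1)$ refers to $x\to\infty$ with these held fixed.

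\section{From primes to products of primes}

Fix an integer $k\ge1$ and a real number $J\ge20$. Put
\[
V_1=\Bigl\lfloor\frac{L}{100k}\Bigr\rfloor,\qquad V_0=\lfloor e^{-J}V_1\rfloor,\qquad \PP=\{p\colon e^{V_0}<p\le e^{V_1}\},
\]
and let $\ell=\sum_{p\in\PP}1/p=J+o(1)$. Let $a_j$ be the $j$-fold Dirichlet convolution of $\ell^{-1}1_\PP$, so that $\sum_ra_j(r)/r=1$. Define
\[
f_j=a_j*f_0\qquad(0\le j\le k).
\]
Then $f_j$ is supported on products of $j+1$ primes and has mean value 1. Also $f_j(n)\ll_kL$ for $n\ll x$.

To treat sums and differences together, fix $\sigma=\pm1$ and $B\ge1$. Call $d\neq0$ \emph{admissible} if $1\le\sigma n+d\le Bx$ for all integers $n\in(x,2x]$. Write
\[
C(f,f';d)=\frac1x\sum_{x<n\le2x}f(n)f'(\sigma n+d).
\]

\begin{lemma}\label{switch}
Let $0\le j<k$ and let $d$ be even and admissible.
\begin{enumerate}
\item[(i)] If the primes have level of distribution $1-e^{-J}/(400k)$, then
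\[
C(f_j+f_{j+1},f_0;d)=2\Sg(d)+O_k\bigl(J^{-1/2}\Sg(d)\bigr).
\]
\item[(ii)] If $k=1$, $\sigma=1$, $|d|\le L$ and Conjecture B holds, then the same formula holds for $C(f_0+f_1,f_1;d)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $x<n\le2x$, let $b_n=f_0(\sigma n+d)$ in part (i) and $b_n=f_1(n+d)$ in part (ii). In part (i), we reset $b_n=0$ for the $O(L)$ values of $n$ with $\sigma n+d$ a prime factor of $d$. This has a negligible effect. In both cases, $b_n=0$ whenever $(n,d)>1$.

Let $\gamma(r)=1/\phi(r)$ if $(r,d)=1$, and $\gamma(r)=0$ otherwise. Let $\nn$ be a random formal product of prime powers, with independent exponents, such that $r\mid\nn$ has probability $\gamma(r)$. Put $R=e^{V_0/3}$ and $D=2x/R^3$. Suppose that
\[
F(n)=\sum_{r\mid n,\ r\le2x/R}\lambda_r,\qquad \lambda_r\ll L\tau(r)^{O(1)}.
\]
Then our hypotheses give
\begin{equation}\label{transfer}
\sum_nb_nF(n)=x\,\E F(\nn)+o(x).
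\end{equation}
As usual, the divisor function is removed by Cauchy's inequality and the trivial bound $O(xL^2/r)$ for the remainder modulo $r$.

Set $a=a_j+a_{j+1}$ and $c=a*\mu$. If $r\mid n$ and $a(r)\ne0$, then $n/r>1$, and so $\Lambda(n/r)=\sum_{m\mid n/r}\mu(m)\log(D/(rm))$. Hence, we have
\begin{equation}\label{identity}
(a*\Lambda)(n)=\sum_{m\mid n}c(m)\log\frac Dm.
\end{equation}
We may ignore those $n$ which are divisible by the square of a prime in $\PP$, or for which $(a*\Lambda)(n)\ne f_j(n)+f_{j+1}(n)$. There are $O(xe^{-V_0}+x^{2/3})$ of them, and every function we sum is $x^{o(1)}$.

Let $\omega(m)$ count the primes of $\PP$ that divide $m$. For the remaining $n$, and $m\mid n$, the definition of $c$ gives
\[
c(m)=(-1)^j\mu(m)\Theta(\omega(m)),\qquad
\Theta(\omega)=\frac{\omega(\omega-1)\cdots(\omega-j+1)}{\ell^j}\Bigl(1-\frac{\omega-j}{\ell}\Bigr).
\]
If $m>D$, then $n/m<R^3=e^{V_0}$. In that case $\omega(m)=\omega(n)$ and $\log(m/D)\le3\log R$.

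Now fix a smooth function $\psi$ supported on $[-1,1]$ with $\psi(0)=1$, and put
\[
\nu(n)=\Bigl(\sum_{l\mid n}\mu(l)\psi\Bigl(\frac{\log l}{\log R}\Bigr)\Bigr)^2,\qquad
\tau_R(n)=\sum_{\substack{l\mid n\\ l<R^3}}1,\qquad
F(n)=\sum_{\substack{m\mid n\\ m\le D}}c(m)\log\frac Dm.
\]
We have $\nu(n)=1$ wherever $f_j(n)+f_{j+1}(n)\ne0$. On multiplying \eqref{identity} by $\nu(n)$, we find that
\begin{equation}\label{approx}
|f_j+f_{j+1}-\nu F|\le3(\log R)\,\nu\,\tau_R\,\bigl(\ell^{-1/2}+\ell^{1/2}\Theta(\omega)^2\bigr).
\end{equation}
The function $\nu F$ involves only divisors up to $DR^2=2x/R$. The right-hand side involves only divisors up to $R^5x^{1/50}$. So \eqref{transfer} applies to both.

We first estimate the expectation of the right-hand side. The variable $\omega(\nn)$ is a sum of independent indicators with total mean $\ell+o(1)$. Its central moments of order $2i$ are $O_i(\ell^i)$, whence $\E\Theta(\omega(\nn))^2\ll_k1/\ell$. It is independent of $\nu(\nn)\tau_R(\nn)$, which depends only on the primes up to $R^3$.

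Write $\psi(y)=\int\Psi(\xi)e^{-(1+i\xi)y}\,d\xi$, where $\Psi$ decays rapidly. The divisor sum in $\nu(n)$ equals
\[
\int\Psi(\xi)\prod_{p\mid n,\ p\le R^3}\bigl(1-p^{-(1+i\xi)/\log R}\bigr)\,d\xi .
\]
Put $m_p=\min\bigl(4,(1+\xi^2)(\log p/\log R)^2\bigr)$, so that $\sum_{p\le R^3}m_p/p\ll\log(2+|\xi|)$. By Cauchy's inequality and independence,
\[
\E\,\nu(\nn)\tau_R(\nn)\ll\int|\Psi(\xi)|\prod_{\substack{p\le R^3\\ p\nmid d}}\Bigl(1-\frac1{p-1}+O\Bigl(\frac{m_p}p\Bigr)\Bigr)d\xi\ll\frac{\Sg(d)}{\log R}.
\]
Thus the right-hand side of \eqref{approx} has expectation $O_k(J^{-1/2}\Sg(d))$.

It remains to evaluate the main term. Write $\nu(n)=\sum_{l\mid n}\lambda_l$, where $l\le R^2$ is squarefree and $\lambda_1=1$. Then
\[
\E\,\nu(\nn)F(\nn)=\sum_l\lambda_l\sum_ra(r)\sum_{m\le D/r}\mu(m)\gamma([l,rm])\log\frac D{rm}.
\]
The terms with $(r,m)>1$ contribute $O(L^{O(1)}e^{-V_0})$, and we always have $(r,l)=1$. In the other terms, write $m=m_1m_2$ with $m_1\mid l$ and $(m_2,l)=1$. Since $D/(rm_1)\ge x^{1/2}$, formula \eqref{gy} shows that the inner sum is
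\[
\gamma(r)\gamma(l)\sum_{m_1\mid l}\mu(m_1)\Bigl(\Sg(lrd)+O\bigl(e^{-c\sqrt{L/2}}\bigr)\Bigr).
\]
The errors total $o(1)$, and the main term vanishes unless $l=1$. What is left is $\sum_ra(r)\gamma(r)\Sg(rd)=(2+o(1))\Sg(d)$. This proves the lemma.
\end{proof}

\section{Products of primes in short intervals}

The results of this section are unconditional. The first is the central estimate of the paper, and we give its proof in the last section.

\begin{lemma}\label{major}
Fix $q$ and $b$ with $(b,q)=1$, and let $L^{k+4}\le h\le x^{1/2}$. For $x$ sufficiently large in terms of $k$, $J$ and $q$, we have
\[
\frac1x\int_x^{2x}\Bigl|\frac{\phi(q)}h\sum_{\substack{y<n\le y+h\\ n\equiv b\ (q)}}f_k(n)-1\Bigr|^2dy\ll k\Bigl(\frac9{10}\Bigr)^k,
\]
with an absolute implied constant.
\end{lemma}

For the minor arcs, put $Z=L^{k+6}$, $H=\lceil Z^2\rceil$ and
\[
I(\alpha)=\frac1x\int_x^{2x}\Bigl|\frac1H\sum_{y<n\le y+H}f_k(n)e^{2\pi in\alpha}\Bigr|^2dy.
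\]

\begin{lemma}\label{minor}
If $(b,q)=1$, $q\le Z$ and $|\alpha-b/q|\le1/(qZ)$, then $I(\alpha)\ll_kq^{-1/2}+o(1)$.
\end{lemma}

Both lemmas depend on a mean value theorem with no logarithmic loss. For a character $\chi$ modulo $q$, and integers $V_0<v\le V_1$ and $0\le w\le kV_1$, define
\[
P_v(t,\chi)=v\sum_{e^{v-1}<p\le e^v}\frac{\chi(p)}{p^{1+it}},\qquad
Q_w(t,\chi)=\sum_{xe^{-w}<m\le4xe^{k-w}}\frac{f_0(m)\chi(m)}{m^{1+it}}.
\]
For any product $U$ of these, write $\|U\|^2=\sum_{\chi}|U(t,\chi)|^2$. This is a function of $t$.

\begin{lemma}\label{mean}
Let $q\le Z$, $T\ge1$, $0\le j\le k$ and $v_1+\dots+v_j\le w\le kV_1$. Put $X=xe^{v_1+\dots+v_j-w}$. Divide $P_{v_1},\dots,P_{v_j}$ into $i$ nonempty groups, with products $U_1,\dots,U_i$. Then
\[
\int_{-T}^T\|U_1\|^2\cdots\|U_i\|^2\|Q_w\|^2\,dt\ll k+O_k\Bigl(q^{i+1}L^{j+1}\frac TX\Bigr),
\]
where the constant multiplying $k$ is absolute.
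\end{lemma}

\begin{proof}
To a tuple $(p_1,\dots,p_j,m)$ of primes in the given ranges, attach $r=p_1\cdots p_j$, $n=rm$ and the weight $v_1\cdots v_j(\log m)/n$. Note that $Xe^{-k}<n\le4Xe^k$ and $X\ge x^{99/100}$.

Apply the orthogonality of characters to each norm, and then Gallagher's lemma \cite{Gal}. The integral is at most $O(\phi(q)^{i+1}T)$ times the sum of the products of the weights over certain pairs of tuples. These are the pairs for which $|\log(n/n')|\le1/T$, $m\equiv m'\pmod q$, and the two products of primes in each group are congruent modulo $q$.

If $n=n'$, then the tuples differ by a permutation. These terms contribute $O_k(q^{i+1}L^{j+1}T/X)$.

For $n\ne n'$, restrict $n$ to one of $O(k)$ intervals $(Y,2Y]$. Then $d=n'-n$ is a nonzero multiple of $q$ with $d\ll Y/T$.

Suppose first that $(r,r')=1$. The solutions of $r'm'-rm=d$ are parametrized by two linear forms, with leading coefficients $r'$ and $r$, on an interval of length $Y/(rr')\ge x^{9/10}$. By \eqref{sieve} and \eqref{phisum}, the number of prime solutions, summed over $d$, is
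\[
\ll\frac{Y}{rr'L^2}\cdot\frac{Y}{T\phi(q)}.
\]
By the Siegel--Walfisz theorem, the sum of $(v_1\cdots v_j)^2/(rr')$ subject to the $i$ group congruences is $(1+o(1))\phi(q)^{-i}$. Hence, each $Y$ contributes $O(1)$.

Suppose next that $g=(r,r')>1$. There are $O(Y/(Tg))$ possible values of $d$, and each has $O(Yg/(rr'))$ integer solutions. The sum of $1/(rr')$ over such pairs is $O_k(e^{-V_0})$. So these terms contribute $o(1)$.
\end{proof}

We next pass from short intervals to Dirichlet polynomials. Let $\xi=\sum_\chi\xi_\chi\chi$ be a linear combination of the characters modulo $q$. For an integer vector $\vv\in(V_0,V_1]^k$, put $|\vv|=v_1+\dots+v_k$ and $\kappa(\vv)=\prod_i(\ell v_i)^{-1}$. Then $\sum_\vv\kappa(\vv)=1+o(1)$. The polynomial
\begin{equation}\label{poly}
D(t)=\sum_\chi\xi_\chi\sum_\vv\kappa(\vv)\,(P_{v_1}\cdots P_{v_k}Q_{|\vv|})(t,\chi)=\sum_n\frac{\beta_n}{n^{1+it}}
\end{equation}
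has $\beta_n=f_k(n)\xi(n)$ for $x<n\le4x$.

For $0<\rho<1$, let $M_\rho(y)=(\rho y)^{-1}\sum_{y<n\le y+\rho y}\beta_n$. Then
\begin{equation}\label{mellin}
\int_0^\infty M_\rho(y)y^{-it}\frac{dy}y=D(t)K_\rho(t),\qquad K_\rho(t)=\frac{(1+\rho)^{1+it}-1}{\rho(1+it)}.
\end{equation}
Here $K_\rho(t)\ll\min(1,1/(\rho|t|))$ and $K_\rho(t)=1+O(\rho(1+|t|))$. For any constant $c$ and $1\le h\le x^{1/2}$, we have
\begin{equation}\label{sv}
\frac1x\int_x^{2x}\Bigl|\frac1h\sum_{y<n\le y+h}\beta_n-c\Bigr|^2dy\ll\sup_{h/(3x)\le\rho\le3h/x}\int_x^{3x}|M_\rho(y)-c|^2\frac{dy}y .
\end{equation}
This is the device of Saffari and Vaughan \cite{SV}. One writes $(y,y+h]$ as the difference of $(y,y+u]$ and $(y+h,y+u]$, and averages over $2h\le u\le3h$.

\begin{proof}[Proof of Lemma \ref{minor}]
Put $h=qZ/L^2$, so that $h\le H/L^2$. Split $(y,y+H]$ into intervals of length $h$ and one shorter interval. On each of them, $e^{2\pi in(\alpha-b/q)}$ is constant up to $O(L^{-2})$. Since $f_k\ll_kL$, it suffices, up to an error $o(1)$, to bound the left-hand side of \eqref{sv} with $c=0$ and $\xi(n)=e^{2\pi ibn/q}1_{(n,q)=1}$.

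The bound for Gauss sums gives $|\xi_\chi|\le\sqrt q/\phi(q)$. Hence, by Cauchy's inequality,
\[
|D(t)|\le\frac{\sqrt q}{\phi(q)}\sum_\vv\kappa(\vv)\,\|P_{v_1}\cdots P_{v_k}\|\,\|Q_{|\vv|}\|.
\]
Apply Plancherel's theorem to \eqref{mellin}, and use Lemma \ref{mean} with $i=1$ and $T=2^mx/h$ for $m=0,1,2,\dots$. We obtain the bound
\[
\ll_k\frac{q}{\phi(q)^2}\Bigl(1+\frac{q^2L^{k+1}}h\Bigr)=\frac q{\phi(q)^2}+\frac{q^2}{\phi(q)^2L^3},
\]
which is sufficient.
\end{proof}

\section{Proofs of the theorems}

Theorems \ref{t1} and \ref{t3} are deduced from the following unconditional statement.

\begin{lemma}\label{pairs}
There is an absolute constant $C_0$ with the following property. Fix $k$, $J$ and $B$, and let $\DD$ be an interval of at least $L^{2k+12}$ admissible integers. Then all but $o(|\DD|)$ of the even $d\in\DD$ satisfy
\[
|C(f_k,f_0;d)-\Sg(d)|\le C_0(19/20)^k\,\Sg(d).
\]
\end{lemma}

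\begin{proof}
We cover $\DD$ by subintervals of length $H$, using no point more than twice, and so may assume that $|\DD|=H$. Let $u$ be a fixed integer, large in terms of $k$ and $J$. Put
\[
z=x^{1/u},\qquad z_0=u^{10},\qquad W=z_0!,\qquad M=\lceil L^{k+4}\rceil,\qquad h=MW .
\]
Abbreviate $C(d)=C(f_k,f_0;d)$, and define the local average
\[
C^\flat(d)=\frac1{M^2}\sum_{i,i'=1}^MC\bigl(d+(i'-\sigma i)W\bigr).
\]
We shall evaluate $C^\flat(d)$ for every even $d$, and then show that $C(d)$ is usually close to it.

We begin with a remark on singular series. For fixed $c>0$, let $\Pi(m)=\prod_{p\mid m,\,p>z_0}(1+c/p)$. If $m$ runs over the nonzero integers of an interval in $[-x^2,x^2]$ whose length lies between $H$ and $4H$, then
\begin{equation}\label{tail}
\sum_m(\Pi(m)-1)\ll_cH/z_0 .
\end{equation}
Indeed, the primes above $L^2$ change $\Pi(m)$ by a factor $1+O(1/L)$. For the other primes, we expand the product as a divisor sum and count multiples.

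Take a set of $i\le4$ distinct integers, occupying $n_p$ classes modulo $p$, and let $\Delta$ be the product of their differences. For a suitable $c$ and any $z'>z_0$, we have
\begin{equation}\label{local}
1-O\Bigl(\frac1{z_0}\Bigr)\le\prod_{z_0<p\le z'}\Bigl(1-\frac{n_p}p\Bigr)\Bigl(1-\frac1p\Bigr)^{-i}\le\Bigl(1+O\Bigl(\frac1{z_0}\Bigr)\Bigr)\Pi(\Delta).
\end{equation}
Let $\Sg_0(d)$ be the corresponding product over $p\le z_0$ for the set $\{0,d\}$. Then $\Sg_0(d)\ll\log z_0$, and \eqref{tail} and \eqref{local} give
\begin{equation}\label{trunc}
\sum_{d\in\DD}|\Sg(d)-\Sg_0(d)|\ll H\frac{\log z_0}{z_0}.
\end{equation}

\smallskip
\emph{The local average.} Let $F(n)=M^{-1}\sum_{i=1}^Mf_k(n+iW)$ and $G(m)=M^{-1}\sum_{i=1}^Mf_0(m+iW)$. Shifting the variable of summation gives
\[
C^\flat(d)=\frac1x\sum_{x<n\le2x}F(n)G(\sigma n+d)+o(1).
\]
Put $\varpi=W/\phi(W)$. Up to $o(1)$, only the classes $n\equiv b\pmod W$ with $(b(\sigma b+d),W)=1$ contribute. There are $\Sg_0(d)W/\varpi^2$ of them.

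Consider sums over $x<n\le2x$ in one such class. Lemma \ref{major} gives
\[
\sum(F(n)-\varpi)^2\ll k(9/10)^k\varpi^2x/W.
\]
The prime number theorem for progressions gives $\sum G(\sigma n+d)\sim\varpi x/W$. Finally, $\sum G(\sigma n+d)^2\ll\varpi^2x/W$. To see this, expand the square. By \eqref{sieve}, a pair of indices differing by $i\ne0$ contributes $O(M^{-2}\varpi^2x|i|/(W\phi(|i|)))$, and the diagonal contributes $o(x)$.

Since $k(9/10)^k\ll(19/20)^{2k}$, Cauchy's inequality yields
\begin{equation}\label{flat}
C^\flat(d)=\Sg_0(d)\bigl(1+O((19/20)^k)\bigr)+o(1)
\end{equation}
for every even $d\in\DD$, with an absolute implied constant.

\smallskip
\emph{The deviation from the local average.} From now on, implied constants may depend on $k$, $J$ and $B$, but not on $u$. We claim that
\begin{equation}\label{dev}
\sum_{d\in\DD}|C(d)-C^\flat(d)|\ll Hu^{-1/2}.
\end{equation}
Choose signs $\epsilon_d$, for $d\in\DD$, that remove the absolute values. The sum becomes $\sum_dc_dC(d)$, where $c=\epsilon-\epsilon*K$. Here the convolution is additive, and $K$ is the probability distribution of $(i'-\sigma i)W$. We have $|c_d|\le2$, and $c$ is supported on an interval $\DD'$ of length between $H$ and $2H$.

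Let $f$ be the restriction of $f_k$ to $(x,2x]$, and put
\[
g(m)=\frac1H\sum_dc_df(\sigma(m-d)).
\]
The sum in \eqref{dev} equals $(H/x)\sum_mf_0(m)g(m)$, and $g$ is supported on $m\ll x$. By Cauchy's inequality, it is enough to prove that
\begin{equation}\label{goal}
\sum_mf_0(m)g(m)^2\ll x/u .
\end{equation}

We first omit the weight $f_0$. By Parseval's identity,
\[
\sum_mg(m)^2=\frac1{H^2}\int_0^1|\widehat\epsilon(\alpha)|^2|1-\widehat K(\alpha)|^2|\widehat f(\alpha)|^2\,d\alpha.
\]
Divide $[0,1]$ into $H$ equal arcs. By the large sieve, the maxima of $|\widehat\epsilon|^2$ on these arcs have sum $O(H^2)$. By Gallagher's lemma, the integral of $|\widehat f|^2$ over the arc with center $\alpha_0$ is $\ll x(I(\alpha_0)+o(1))$.

Choose a reduced fraction $b/q$ with $q\le Z$ and $|\alpha_0-b/q|\le1/(qZ)$. If $q>z_0$, then $I(\alpha_0)\ll z_0^{-1/2}$ by Lemma \ref{minor}. If $q\le z_0$, then $q\mid W$, and so $1-\widehat K\ll h/Z\ll WL^{-2}$ on the arc. In this case the trivial bound $I(\alpha_0)\ll L^2$ suffices. Hence, we have
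\begin{equation}\label{l2}
\sum_mg(m)^2\ll xu^{-5}.
\end{equation}

Next, for $y\in\{z_0,z\}$ and any integer $n$, let $\Lambda_y(n)=\prod_{p\le y}(1-1/p)^{-1}$ if $n$ has no prime factor up to $y$, and let $\Lambda_y(n)=0$ otherwise. Put $\delta=\Lambda_z-\Lambda_{z_0}$. We have $f_0(m)\ll u\Lambda_z(m)$ for $z<m\ll x$. Since $u$ is large enough that $z<e^{V_0}$, we also have $f\ll u\Lambda_z$. Thus,
\begin{equation}\label{split}
\sum_mf_0(m)g(m)^2\ll u(\log z_0)\sum_mg(m)^2+u|Y|+o(x),
\end{equation}
where
\[
Y=\sum_m\delta(m)g(m)^2=\frac1{H^2}\sum_{|j|<2H}\sum_nf(n)f(n+j)\sum_dc_dc_{d-\sigma j}\,\delta(\sigma n+d).
\]
The term $j=0$ is $o(x)$. The upper bound sieve shows that $\sum_{j\ne0}\sum_nf(n)f(n+j)\ll u^2Hx$, the sum being over $|j|<2H$. We apply Cauchy's inequality in $j$ and $n$, majorize $f$ by $u\Lambda_z$, and expand the square. Since $\delta$ is even, this gives
\[
Y^2\ll\frac{u^4x}{H^3}\sum_{0<|j|<2H}\ \sum_{d_1,d_2\in\DD'}|S(j,d_1,d_2)|+o(x^2),
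\]
where
\[
S(j,d_1,d_2)=\sum_{x<n\le2x}\Lambda_z(n)\Lambda_z(n+j)\delta(n+\sigma d_1)\delta(n+\sigma d_2).
\]

There are $O(H^2)$ triples for which the four shifts are not distinct. Each has $S\ll xL^4$, so they are negligible. For the other triples, expand both factors $\delta$. The fundamental lemma of the sieve \cite[Theorem 2.5]{HR} evaluates each of the four resulting sums as $x(1+O(e^{-u}))$ times the product of its local densities.

The part of this product over $p\le z_0$ is the same for all four sums, and is $O((\log z_0)^4)$. The part over $z_0<p\le z$ satisfies \eqref{local}. The four sums occur with signs $+,-,-,+$, so the main terms cancel, and
\[
S(j,d_1,d_2)\ll x(\log z_0)^4\bigl(e^{-u}+z_0^{-1}+\Pi(\Delta)-1\bigr).
\]
Now $\Pi(\Delta)$ is at most the mean of $\Pi(m)^6$ over the six differences $m$. Each difference runs through an interval when one of $j,d_1,d_2$ varies. So \eqref{tail} applies with a larger $c$, and we find that
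\[
Y\ll xu^2(\log z_0)^2z_0^{-1/2}\ll xu^{-2}.
\]
Together with \eqref{l2} and \eqref{split}, this proves \eqref{goal}, and hence \eqref{dev}.

By \eqref{trunc} and \eqref{dev}, all but $O(Hu^{-1/2})$ of the $d\in\DD$ satisfy
\[
|C(d)-C^\flat(d)|+|\Sg(d)-\Sg_0(d)|\le(19/20)^k.
\]
For even such $d$, the required inequality follows from \eqref{flat} and $\Sg(d)>1$. The constant $C_0$ does not depend on $u$. Since $u$ may be arbitrarily large, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Choose $k_0$ with $C_0(19/20)^{k_0}<1$. Apply Lemma \ref{pairs} with $x/2$ in place of $x$, and with $\sigma=-1$, $B=4$ and $J=20$. It shows that $C(f_k,f_0;d)>0$ for almost all even $d\in\DD$. The primes in $\PP$ exceed $x^{c/k}$, and so does the remaining factor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Choose an even $k\ll\log(2/\varepsilon)$ with $C_0(19/20)^k\le\varepsilon/4$, and put $A=2k+12$. Since $k$ is even, the alternating sum of the formulas in Lemma \ref{switch}(i), over $0\le j<k$, gives
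\[
C(f_0,f_0;d)=C(f_k,f_0;d)+O_k\bigl(J^{-1/2}\Sg(d)\bigr).
\]
Fix $J$ so that the error is at most $\varepsilon\Sg(d)/4$, and take $\theta=1-e^{-J}/(400k)$. Neither choice depends on $B$. By Lemma \ref{pairs}, almost all even $d$ in any admissible interval of length at least $L^A$ satisfy
\begin{equation}\label{weighted}
|C(f_0,f_0;d)-\Sg(d)|\le\tfrac12\varepsilon\,\Sg(d).
\end{equation}

Apply \eqref{weighted} with $x/2^i$ in place of $x$, for $1\le i\le i_0$, where $i_0$ is fixed and large in terms of $\varepsilon$. For part (i), take $\sigma=1$ and the shift $-d$. For part (ii), take $\sigma=-1$ and the shift $d$. In both cases we may take $B=2^{i_0+1}$.

The product of the two logarithms is $(1+o(1))L^2$, except for the $O(x/L^3)$ pairs whose second prime is below $x/L^3$. By \eqref{sieve}, the pairs with first prime at most $x/2^{i_0}$ number $O(2^{-i_0}\Sg(d)x/L^2)$. In part (ii), those with first prime above $x$ number $O(\Sg(d)x/L^3)$. Summing over $i$ completes the proof.
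\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Take $k=1$ and $\sigma=1$, and in this proof put $H=\lambda L$, with $\lambda\le1$. Let $d<H$ be positive and even. Apply Lemma \ref{switch}(i) to $-d$ and Lemma \ref{switch}(ii) to $d$. Since $C(f,f';-d)=C(f',f;d)+o(1)$ for the functions involved, subtraction gives
\begin{equation}\label{twice}
C(f_0,f_0;d)=C(f_1,f_1;d)+O\bigl(J^{-1/2}\Sg(d)\bigr).
\end{equation}
The advantage of $f_1$ is that its diagonal term is small, namely $C(f_1,f_1;0)\ll L/J$.

By Cauchy's inequality and the prime number theorem,
\[
\sum_{\substack{b\ (W)\\ (b,W)=1}}\frac1x\int_x^{2x}\Bigl(\sum_{\substack{y<n\le y+H\\ n\equiv b\ (W)}}f_1(n)\Bigr)^2dy\ge(1+o(1))\frac{H^2}{\phi(W)}.
\]
On expanding the square, we see that the left-hand side equals
\[
HC(f_1,f_1;0)+2\sum_{\substack{0<d<H\\ W\mid d}}(H-d)\,C(f_1,f_1;d)+o(1).
\]
Choose $J$ large in terms of $\lambda$ and $W$. Then \eqref{twice} and \eqref{phisum} give
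\[
\sum_{\substack{0<d<H\\ W\mid d}}C(f_0,f_0;d)\ge\frac{H}{3\phi(W)}.
\]
So there are at least $Hx/(4\phi(W)L^2)$ prime pairs $p$, $p+d$ with $x<p\le2x$, $0<d<H$ and $W\mid d$.

We now remove the pairs that are not consecutive. For $0<d'<d$, the sieve \cite{HR} bounds the number of $p\le2x$ with $p+d'$ and $p+d$ both prime by
\[
\ll\frac{x}{L^3}\cdot\frac d{\phi(d)}\cdot\frac{d'}{\phi(d')}\cdot\frac{d-d'}{\phi(d-d')}.
\]
Sum over $d'$ by Cauchy's inequality, and then over $d$ by \eqref{phisum}. The total is $O(\lambda Hx/(\phi(W)L^2))$. If $\lambda_0$ is a small enough absolute constant, at least half of the pairs just counted survive. Replacing $x$ by $x/3$ gives the lower bound in the theorem. The upper bound follows from \eqref{sieve} and \eqref{phisum}.

There are at most $\lambda L/W$ positive multiples of $W$ up to $\lambda L$. Hence, every jumping champion $d^*$ is even for large $x$ and satisfies
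\[
\frac{W}{\phi(W)}\frac{x}{L^2}\ll N(x,d^*)\le\pi_2(x,d^*)\ll\Sg(d^*)\frac x{L^2},
\]
with absolute constants. Since $W/\phi(W)$ can be arbitrarily large, $\Sg(d^*)\to\infty$. Finally, $\Sg(d)$ is bounded when $d$ has a bounded number of distinct prime factors.
\end{proof}

\section{Proof of Lemma \ref{major}}

Take $\xi(n)=\phi(q)1_{n\equiv b\,(q)}$ in \eqref{poly}. Then $|\xi_\chi|=1$, and Cauchy's inequality gives
\[
|D(t)|\le\sum_\vv\kappa(\vv)G_\vv(t),\qquad G_\vv=\|P_{v_1}\|\cdots\|P_{v_k}\|\,\|Q_{|\vv|}\|.
\]
In this section, implied constants may depend on $k$, $J$ and $q$, except where we say that they are absolute.

Let $\rho\asymp h/x$ be as in \eqref{sv}, and put $\rho_1=L^{-10}$. By the Siegel--Walfisz theorem, $M_{\rho_1}(y)=1+o(1)$ for $x\le y\le3x$. By \eqref{mellin} and \eqref{sv}, it therefore suffices to bound
\[
\int_{-\infty}^\infty|D(t)|^2|K_\rho(t)-K_{\rho_1}(t)|^2\,dt.
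\]
Put $T=L/\rho$, so that
\begin{equation}\label{room}
L^{k+1}T/x\ll L^{-2}.
\end{equation}
The range $|t|\le L^2$ contributes $o(1)$, because there $D(t)\ll1$ and $K_\rho-K_{\rho_1}\ll L^{-8}$. The range $|t|>T$ contributes $o(1)$, by Lemma \ref{mean} on dyadic intervals and the decay of the kernels.

Let $\mathcal T=\{t\colon L^2\le|t|\le T\}$. It remains to prove that
\begin{equation}\label{target}
\int_{\mathcal T}\Bigl(\sum_\vv\kappa(\vv)G_\vv\Bigr)^2dt\ll k\Bigl(\frac9{10}\Bigr)^k,
\end{equation}
with an absolute constant. By Lemma \ref{mean} and \eqref{room}, we already have
\begin{equation}\label{trivial}
\int_{\mathcal T}G_\vv^2\,dt\ll k,
\end{equation}
again with an absolute constant.

\smallskip
\emph{Very large values.} Let $\mathcal S$ be the set of $t\in\mathcal T$ at which $\|P_v\|>e^{-v/10}$ for some $v$. Fix $v$ and $\chi$, and put $i=\lceil L/v\rceil$. This is bounded, and $x\le e^{vi}\le x^{101/100}$.

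By the discrete mean value theorem \cite[Theorem 9.4]{IK}, the sum of $|P_v(t,\chi)|^{2i}$ over any $1$-separated subset of $[-T,T]$ is $O(L^{O(1)})$. Hence, at most $O(e^{vi/5}L^{O(1)})$ points of such a set have $|P_v(t,\chi)|>q^{-1/2}e^{-v/10}$. It follows that $\mathcal S$ meets $O(x^{1/4})$ unit intervals with integer endpoints.

The Hal\'asz--Montgomery inequality \cite[Theorem 9.6]{IK} states that, for $R$ points $t_r\in[-T,T]$ that are $1$-separated,
\[
\sum_r\Bigl|\sum_{m\le N}b_mm^{-it_r}\Bigr|^2\ll(N+RT^{1/2})(\log2T)\sum_m|b_m|^2 .
\]
The polynomial $Q_w$ has length at least $x^{99/100}$, so this gives $\int_{\mathcal S}\|Q_w\|^2\,dt\ll L^2$.

Since $v\gg L$, the Vinogradov--Korobov zero-free region for the fixed modulus $q$ gives
\[
P_v(t,\chi)\ll|t|^{-1}+\exp(-L^{1/4})\ll L^{-2}\qquad(t\in\mathcal T).
\]
Hence, $\int_{\mathcal S}G_\vv^2\,dt\ll L^{-2}$, and $\mathcal S$ contributes $o(1)$ to \eqref{target}.

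\smallskip
\emph{Inactive scales.} Put $s=\lceil\log L\rceil$ and $X_v(t)=e^{v/2}\|P_v\|$. Call $v$ \emph{active} at $t$ if $X_v\ge1/L$ and
\begin{equation}\label{active}
X_{v-g}\le sg\,e^{-s/2}X_v\qquad\text{for all integers $g$ with }s\le g<v-V_0 .
\end{equation}
If $v$ is not active, then one of these conditions fails, and so
\[
\|P_v\|^2\le\frac{e^{-v}}{L^2}+\frac{e^s}{s^2}\sum_{s\le g<v-V_0}\frac{e^{-g}}{g^2}\|P_{v-g}\|^2 .
\]
Take $v=v_i$ and insert this bound into $G_\vv^2$, leaving $Q_{|\vv|}$ and the other factors unchanged. We integrate over $\mathcal T$ using Lemma \ref{mean} and \eqref{room}.

When $P_{v_i}$ is deleted, we have $X=xe^{-v_i}$, and the integral is $O(e^{v_i})$. When it is replaced by $P_{v_i-g}$, we have $X=xe^{-g}$, and the integral is $\ll1+e^gL^{-2}\ll e^{g-s}$. Therefore,
\[
\int_{\mathcal T}G_\vv^2\,1_{v_i\text{ inactive}}\,dt\ll\frac1{L^2}+\frac1{s^2}=o(1),
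\]
uniformly in $\vv$ and $i$. By Cauchy's inequality, the terms with an inactive coordinate contribute $o(1)$ to \eqref{target}.

\smallskip
\emph{Active scales.} Fix $t\in\mathcal T\setminus\mathcal S$, so that $X_v\le e^{2v/5}$ for every $v$. Let $V_0<V\le V_1$. Among the active $v\le V$, if there are any, select $u_1<\dots<u_n$ greedily so that the gaps $g_i=u_{i+1}-u_i$ are at least $s$. The number of active $v\le V$ is then at most $ns$.

If $n-1<V/s^2$, then $ns=o(V)$. Suppose instead that $n-1\ge V/s^2$. By \eqref{active}, we have $X_{u_{i+1}}\ge e^{s/2}X_{u_i}/(sg_i)$. Since $\sum g_i\le V$, the inequality of arithmetic and geometric means gives
\[
e^{2V/5}\ge X_{u_n}\ge\frac1L\prod_{i<n}\frac{e^{s/2}}{sg_i}\ge\frac1L\Bigl(\frac{e^{s/2}(n-1)}{sV}\Bigr)^{n-1}\ge\frac1L\Bigl(\frac{e^{s/2}}{s^3}\Bigr)^{n-1}.
\]
Taking logarithms and recalling that $V\gg L$, we obtain $ns\le(4/5+o(1))V$.

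Thus, in either case, at most $(4/5+o(1))V$ of the scales $v\le V$ are active, uniformly in $t$ and $V$. By partial summation and $J\ge20$,
\[
\sum_{v\text{ active}}\frac1{\ell v}\le\Bigl(\frac45+o(1)\Bigr)\frac{J+1}{J}\le\frac9{10}.
\]
Whether $v$ is active at $t$ does not depend on the other coordinates of $\vv$. Hence, the vectors whose coordinates are all active have total weight $\sum\kappa(\vv)\le(9/10)^k$. By Cauchy's inequality,
\[
\Bigl(\sum_{\text{all }v_i\text{ active}}\kappa(\vv)G_\vv(t)\Bigr)^2\le\Bigl(\frac9{10}\Bigr)^k\sum_\vv\kappa(\vv)G_\vv(t)^2 .
\]
Integrating over $\mathcal T\setminus\mathcal S$ and applying \eqref{trivial}, we obtain \eqref{target}. This completes the proof of Lemma \ref{major}. \qed

\end{document}
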